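\documentclass[11pt,reqno]{amsart}
\usepackage{geometry,amssymb,amsmath,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{ques}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A spectral gap for 1-forms in negative curvature]{A spectral gap for 1-forms on universal covers of closed negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Laplacian on square-integrable 1-forms has a spectral gap on the universal cover of every closed negatively curved manifold of dimension at least four. No pinching is assumed, and it is enough that the manifold be aspherical with word-hyperbolic fundamental group. In dimension four it follows that zero belongs to the spectrum only in the middle degree, where it is an isolated eigenvalue. We deduce the gap from a theorem on cocycles in Banach representations whose matrix coefficients decay fast enough. The rate of decay that we require is optimal in dimension four.
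\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the bottom of the spectrum of the Hodge Laplacian $\Delta_p$, acting on square-integrable $p$-forms on the universal cover $\widetilde M$ of a closed negatively curved manifold $M$. We say that $\Delta_p$ has a \emph{spectral gap} if zero is not in its spectrum. On functions, negative curvature always produces a gap. On forms it does not do so for any local reason. Donnelly--Xavier \cite{DX} obtained a gap away from the middle degrees when the curvature is sufficiently pinched, and Anderson \cite{And} showed that some pinching is needed if there is no compact quotient.

One is left with the question of whether a compact quotient can take the place of pinching. The Dodziuk--Singer conjecture predicts that it can, as far as the kernel of $\Delta_p$ is concerned; see \cite[Chapter 11]{Luck}. A gap is a stronger property than a trivial kernel. For example, $\HH^3$ carries no square-integrable harmonic forms, and yet zero is in the spectrum of its Laplacian on 1-forms. Our first theorem settles the question for 1-forms.

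\begin{thm}\label{thm:gap}
Let $M$ be a closed aspherical Riemannian manifold of dimension $n\geq 4$ with word-hyperbolic fundamental group, for instance a closed manifold of negative sectional curvature. There is $\lambda_0>0$ such that
\[
\|d\alpha\|_{L^2}^2+\|d^*\alpha\|_{L^2}^2\geq \lambda_0\|\alpha\|_{L^2}^2
\]
for every compactly supported smooth 1-form $\alpha$ on $\widetilde M$.
\end{thm}

The conclusion fails for $\HH^2$ and $\HH^3$, so the bound on $n$ cannot be lowered. In the two lowest dimensions that it covers, the theorem determines the degrees in which zero belongs to the spectrum.

\begin{cor}\label{cor:low}
Let $M$ be as in Theorem~\ref{thm:gap}. If $n=4$, then $\Delta_p$ has a spectral gap for $p\neq2$, and zero is an isolated eigenvalue of $\Delta_2$. If $n=5$, then zero is in the spectrum of $\Delta_p$ exactly for $p=2,3$.
\end{cor}

For $n=4$ the heat kernel on forms therefore converges exponentially fast to the harmonic projection. All Novikov--Shubin invariants equal $\infty^+$, which verifies the positivity conjecture of Lott--L\"uck \cite{LL} for these manifolds. By Atiyah's $L^2$-index theorem, the corollary also gives $\chi(M)>0$.

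We will derive Theorem~\ref{thm:gap} from a statement about group cohomology. Let $\Gamma$ act properly and cocompactly by isometries on a proper geodesic Gromov hyperbolic space $X$. Fix $o\in X$ and write $|x|=d(o,xo)$ for $x\in\Gamma$. Give $Z=\partial X$ a visual metric
\[
\rho(\xi,\eta)\asymp a^{-(\xi|\eta)_o},\qquad a>1 .
\]
If $X$ is CAT$(-1)$ one may take $a=e$. Say that $Z$ has the \emph{Alexander property} if it is connected, locally connected and has more than one point, and if for every closed totally disconnected subset $T\subset Z$, possibly empty,
\[
Z\setminus T\ \text{is connected}\qquad\text{and}\qquad \check H^1(Z\setminus T;\mathbb{Z}/2)=0 .
\]
By Alexander duality, spheres of dimension at least three have this property. The 2-sphere does not.

\begin{thm}\label{thm:cocycle}
Suppose that $Z$ has the Alexander property. Let $\pi$ be an isometric representation of $\Gamma$ on a real Banach space $E$. Assume that there are constants $C$ and $1\leq\kappa<a$ with
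\begin{equation}\label{eq:decay}
\sum_{|x|\leq k}\inner{\pi(x)u}{v}^2\leq C\kappa^k\|u\|^2\|v\|^2
\qquad (u\in E,\ v\in E^*,\ k\geq0).
\end{equation}
Then every cocycle, that is, every map $b\colon\Gamma\to E$ with $b(xy)=b(x)+\pi(x)b(y)$, is bounded.
\end{thm}

For cocompact lattices acting on $\HH^4$, the threshold $a=e$ cannot be replaced by any larger number; see Section~\ref{sec:questions}.

\subsection{Relation to other work}
The theorem of Donnelly--Xavier gives a gap on 1-forms when the curvature lies in $[-1,-\delta^2]$ with $\delta>2/(n-1)$. Ballmann--Br\"uning \cite{BB} improved the constant. Without pinching, Gromov \cite{GroK} proved that there is a gap outside the middle degree when $M$ is negatively curved and K\"ahler. A gap on 1-forms is also known when $\pi_1(M)$ has property (T). To our knowledge the general case was open in every dimension $n\geq4$. The surveys \cite{Lott} and \cite[Chapter 12]{Luck} describe the background on zero in the spectrum.

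There has been recent progress on the kernel. A preprint of OpenAI \cite{OAI} proves the Singer conjecture for all closed aspherical 4-manifolds, and a preprint of Choi \cite{Choi} proves it when the fundamental group virtually embeds in a right-angled Artin group. These are theorems about $L^2$-Betti numbers, whose vanishing leaves open whether the spectrum accumulates at zero. We do not use them.

The study of first $\ell^p$-cohomology through boundary values goes back to Pansu \cite{Pan}, Gromov \cite{GroA} and Bourdon--Pajot \cite{BP}. The sets that we call leaves are analogues of the $\ell^p$-cosets studied by Bourdon--Kleiner \cite{BoK}. Our boundary functions need not be continuous, and we control them by averaging over continua. The argument of Section~\ref{sec:main} rests on the fact that a nested family of walls cuts a finite set in only finitely many ways. This is familiar from Rips' theory of actions on real trees \cite{BF}, although we need no result from that theory.

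\subsection{Organization}
Section~\ref{sec:heur} explains the proof informally. Section~\ref{sec:prelim} collects what we need about the geometry and topology of $Z$. In Section~\ref{sec:analytic} we define the boundary values of a cocycle, and in Section~\ref{sec:walls} we use an unbounded cocycle to construct a one-parameter family of walls in $Z$. Theorem~\ref{thm:cocycle} is proved in Section~\ref{sec:main}, and Theorem~\ref{thm:gap} and its corollary in Section~\ref{sec:gap}. Section~\ref{sec:questions} discusses sharpness and some open questions.

\section{Heuristics}\label{sec:heur}

Nothing in this section is used later. Think of $Z$ as $S^3$, and suppose that $b$ is an unbounded cocycle. Each $v\in E^*$ gives a function $\inner{b(\cdot)}{v}$ on $\Gamma$, and hence a function on $Z$. Cover $Z$ by balls of radius $a^{-k}$. The hypothesis \eqref{eq:decay} says roughly that the squares of the oscillations of such a function on these balls add up to at most $\kappa^k$.

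\subsection{Level sets do not cross}
Take two such functions $f$ and $g$. By Cauchy--Schwarz, about $\kappa^k$ balls at most can meet both a typical level set of $f$ and a typical level set of $g$. Two surfaces that cross in $S^3$ have a curve in common, and a curve meets about $a^k$ balls or more. Since $\kappa<a$, every $g$ must be constant on a typical level surface of $f$. So $b$ itself takes a single value in $E$ on that surface. We call such a surface a wall.

\subsection{Nearby walls stay together}
Consider a packet of walls whose values in $E$ are very close. The group magnifies small pieces of $Z$, but it moves the values by isometries of $E$. The packet therefore looks equally narrow in $E$ at every scale. We will show that, each time the scale shrinks by a large factor $a^R$, at least half of a narrow packet passes together through about $a^R$ smaller balls. After $m$ steps there are about $a^{Rm}$ balls on which $f$ oscillates by about $2^{-m}$. For large $R$ this contradicts the bound $\kappa^{Rm}$.

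\section{Preliminaries on the boundary}\label{sec:prelim}

Until the end of Section~\ref{sec:main} we work under the hypotheses of Theorem~\ref{thm:cocycle}. We refer to \cite[Chapter III.H]{BH} for standard facts about hyperbolic spaces. Normalize $\rho$ so that $\diam Z=1$. The group $\Gamma$ is non-elementary, and acts minimally on $Z$ by bilipschitz maps.

Balls $B(\xi,r)$ are open. A \emph{continuum} is a compact connected set with more than one point. A continuum has positive Hausdorff measure $\cH^1$, so a compact $\cH^1$-null set is totally disconnected. A closed set \emph{separates} $\xi$ from $\eta$ if these points lie in different components of its complement.

\subsection{Magnification}
There is $A\geq1$ such that, for each $\xi\in Z$ and $0<r\leq1$, some $\gamma\in\Gamma$ satisfies
\begin{equation}\label{eq:zoom}
A^{-1}\min\Big\{1,\frac{\rho(\eta,\zeta)}r\Big\}\leq\rho(\gamma\eta,\gamma\zeta)\leq A\min\Big\{1,\frac{\rho(\eta,\zeta)}r\Big\}
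\qquad(\eta\in B(\xi,r),\ \zeta\in Z).
\end{equation}
Indeed, choose $\gamma^{-1}o$ within bounded distance of the point at distance $\log_a(1/r)$ along a ray from $o$ to $\xi$. Changing the base point in the Gromov product gives
\[
\rho(\gamma\eta,\gamma\zeta)\asymp
\frac{r\,\rho(\eta,\zeta)}{\max\{r,\rho(\xi,\eta)\}\max\{r,\rho(\xi,\zeta)\}},
\]
and \eqref{eq:zoom} follows. We say that $\gamma$ \emph{magnifies} $B(\xi,r)$. The following consequence is well known; compare \cite{BK}.

\begin{lem}\label{lem:llc}
There is $\Lambda\geq1$ with the following properties.
\begin{enumerate}
\item Any distinct $\xi,\eta\in Z$ lie in a connected subset of $B(\xi,\Lambda\rho(\xi,\eta))$.
\item Any two points outside a ball $B(\zeta,r)$ lie in a connected set disjoint from $B(\zeta,r/\Lambda)$.
\end{enumerate}
\end{lem}

\begin{proof}
By local connectedness and compactness there is $\eps>0$ such that points at distance at most $\eps$ lie in a connected set of diameter less than $1/A$. Let $\Lambda\geq\max\{2,A/\eps\}$ and $r=\Lambda\rho(\xi,\eta)$. If $r>1$, use the connected set $Z$. Otherwise let $\gamma$ magnify $B(\xi,r)$. Then $\rho(\gamma\xi,\gamma\eta)\leq\eps$, and the preimage of a connected set of diameter less than $1/A$ through these two points lies in $B(\xi,r)$. This proves (1).

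For $\zeta'\in Z$, the space $Z\setminus\{\zeta'\}$ is connected, locally connected and locally compact. Hence $Z\setminus B(\zeta',1/(2A))$ lies in a compact connected set missing $\zeta'$. By compactness there is $\eps'>0$ such that, for every $\zeta'$, the set $Z\setminus B(\zeta',1/A)$ lies in a connected set disjoint from $B(\zeta',\eps')$. Apply this to $\zeta'=\gamma\zeta$, where $\gamma$ magnifies $B(\zeta,r)$, and pull back. This proves (2) once $\Lambda\geq A/\eps'$.
\end{proof}

\subsection{Cuts}
A \emph{cut} is a partition $Z=U^-\sqcup K\sqcup U^+$ in which $U^-$ and $U^+$ are open, $K=\partial U^-=\partial U^+$, and $K\setminus T$ is nonempty and connected for every closed totally disconnected $T\subset Z$. In particular $K$ is a continuum. We call $U^\pm$ the \emph{sides} of the cut, and often denote the cut by $K$ alone. The next lemma is the classical argument of Alexandroff that minimal separators are Cantor manifolds.

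\begin{lem}\label{lem:cut}
If a closed set $F$ separates $\xi$ from $\eta$, there is a cut with $K\subset F$, $\xi\in U^-$ and $\eta\in U^+$. Every cut with $\xi$ and $\eta$ on opposite sides satisfies
\begin{equation}\label{eq:cutsize}
\dist(\xi,K)<\Lambda\rho(\xi,\eta),\qquad \diam K\geq\Lambda^{-1}\dist(\{\xi,\eta\},K).
\end{equation}
\end{lem}

\begin{proof}
Let $W$ be the component of $Z\setminus F$ containing $\xi$, and let $U^+$ be the component of $Z\setminus\overline W$ containing $\eta$. Put $K=\partial U^+$ and $U^-=Z\setminus\overline{U^+}$. Then $W\subset U^-$ and $K\subset\partial W\subset F$, so $K=\partial U^-$. No proper closed subset of $K$ separates $\xi$ from $\eta$, because $W\cup\{\zeta\}\cup U^+$ is connected for every $\zeta\in K$.

Let $T$ be closed and totally disconnected; we may assume $T\subset K$. Since $Z\setminus T$ is connected, $T\neq K$. If $K\setminus T$ were disconnected, we could write $K=K_1\cup K_2$ with $K_1,K_2$ proper closed subsets and $K_1\cap K_2=T$. Apply the Mayer--Vietoris sequence to the open sets $Z\setminus K_1$ and $Z\setminus K_2$. Since $\check H^1(Z\setminus T;\mathbb Z/2)=0$, the indicator function of $U^+$ on $Z\setminus K$ is a sum $h_1+h_2$ of locally constant functions $h_i\colon Z\setminus K_i\to\mathbb Z/2$. But $h_i(\xi)=h_i(\eta)$ for both $i$, which is a contradiction.

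The inequalities \eqref{eq:cutsize} follow from Lemma~\ref{lem:llc}, since $K$ meets every connected set containing $\xi$ and $\eta$.
\end{proof}

\subsection{Cells}
For each integer $k\geq0$ choose a maximal $a^{-k}$-separated subset of $Z$. Index its points by a set $\cQ_k$, whose elements we call \emph{cells of level $k$}. For a cell $q\in\cQ_k$ with center $p_q$, put $B_q=B(p_q,a^{-k})$ and $\lambda B_q=B(p_q,\lambda a^{-k})$. The balls of each level cover $Z$. Choose $x_q\in\Gamma$ so that $x_qo$ is within a fixed distance of the point at distance $k$ along a ray from $o$ to $p_q$. Hyperbolicity and properness give the following standard facts, for a suitable constant $D$.
\begin{enumerate}
\item[(a)] For fixed $\lambda$, the balls $\lambda B_q$ with $q\in\cQ_k$ have overlap bounded independently of $k$.
\item[(b)] If $q\in\cQ_k$, $q'\in\cQ_{k+j}$ with $j\geq0$, and $2B_q$ meets $2B_{q'}$, then $|x_q^{-1}x_{q'}|\leq j+D$.
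\item[(c)] If $q\in\cQ_k$, then $\big||x_q|-k\big|\leq D$. The map $q\mapsto x_q$ has fibers of bounded size, and every point of $\Gamma o$ is within $D$ of some $x_qo$.
\item[(d)] For fixed $\xi$ and $\lambda$, the points $x_qo$ with $\xi\in\lambda B_q$ stay within bounded distance of a ray to $\xi$.
\end{enumerate}
For each $k$ fix a continuous partition of unity $(\psi_q)_{q\in\cQ_k}$ subordinate to the balls $B_q$. Given a function $f$ on $\Gamma$, define continuous functions on $Z$ by
\[
f_k=\sum_{q\in\cQ_k}f(x_q)\psi_q .
\]

\section{Analytic preliminaries: boundary values of a cocycle}\label{sec:analytic}

Fix a cocycle $b$, and write $\gamma\cdot u=\pi(\gamma)u+b(\gamma)$ for the associated isometric action on $E$. We may replace $E$ by the closed span of $b(\Gamma)$, which is invariant and still satisfies \eqref{eq:decay} by Hahn--Banach. So assume that $E$ is separable. Choose a countable subset $\cD$ of the unit ball of $E^*$, invariant under the operators $\pi(x)^*$, such that $\|u\|=\sup_{v\in\cD}|\inner uv|$ for all $u$. Put
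\[
f^v(x)=\inner{b(x)}v,\qquad \cF=\{f^v:v\in\cD\}.
\]
Implicit constants may depend on $b$, but not on $f\in\cF$.

\subsection{Energy}
Since $f^v(ys)-f^v(y)=\inner{\pi(x^{-1}y)b(s)}{\pi(x)^*v}$, the hypothesis \eqref{eq:decay} gives
\begin{equation}\label{eq:energy}
\sum_{|x^{-1}y|\leq j}\ \sum_{|s|\leq R}|f(ys)-f(y)|^2\lesssim_R\kappa^j
\qquad(f\in\cF,\ x\in\Gamma,\ j\geq0).
\end{equation}
Fix $\theta$ with $a^{-1}<\theta<\kappa^{-1}$. For $f\in\cF$ and $q\in\cQ_k$ define
\begin{gather*}
\nabla f(q)=\max_{|s|\leq D+1}|f(x_qs)-f(x_q)|,\qquad
e_j(q)=\sum_{\substack{q'\in\cQ_{k+j}\\ B_{q'}\cap 2B_q\neq\emptyset}}\nabla f(q')^2,\\
\omega_f(q)^2=\sum_{j\geq0}\theta^je_j(q).
\end{gather*}
The number $\omega_f(q)$ will serve as the oscillation of $f$ on $B_q$. By (b), (c) and \eqref{eq:energy} we have $e_j(q)\lesssim\kappa^j$. By (a), (c) and \eqref{eq:energy} we have $\sum_{q\in\cQ_k}e_j(q)\lesssim\kappa^{k+j}$. Hence
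\begin{equation}\label{eq:omega}
\omega_f(q)\lesssim1,\qquad \sum_{q\in\cQ_k}\omega_f(q)^2\lesssim\kappa^k .
\end{equation}

\begin{lem}[Averaging over a continuum]\label{lem:average}
There is a constant $C_1$ with the following property. Let $q\in\cQ_k$, and let $K$ be a continuum of diameter at least $a^{-k}$ that meets $B_q$. Then $K$ carries a probability measure $\mu$, vanishing on $\cH^1$-null sets, such that for all $f\in\cF$ and $j\geq0$,
\[
\int|f_{k+j}-f(x_q)|\,d\mu\leq C_1\omega_f(q),
\qquad
\int|f_{k+j+1}-f_{k+j}|\,d\mu\lesssim(\kappa/a)^{j/2}.
\]
\end{lem}

\begin{proof}
Pick $\zeta\in K\cap B_q$. The function $\rho(\zeta,\cdot)$ takes every value in $[0,a^{-k}/2]$ on $K$. Let $\mu$ be a probability measure on $K$ that this function sends to normalized Lebesgue measure on that interval. Then $\mu$ is supported in $2B_q$, and gives mass at most $4a^kr$ to each ball of radius $r$. In particular it vanishes on $\cH^1$-null sets, and by (a),
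\[
\sum_{q'\in\cQ_{k+j}}\mu(B_{q'})^2\lesssim a^{-j}.
\]
By (b), we have $|f_k-f(x_q)|\leq\nabla f(q)$ on $2B_q$, and
\[
|f_{k+j+1}-f_{k+j}|\leq\sum_{q'\in\cQ_{k+j}}\nabla f(q')\psi_{q'}
\]
everywhere. By Cauchy--Schwarz,
\[
\int|f_{k+j+1}-f_{k+j}|\,d\mu\lesssim a^{-j/2}e_j(q)^{1/2}.
\]
This gives the second estimate. The right side is at most $(a\theta)^{-j/2}\omega_f(q)$, and summing over $j$ gives the first.
\end{proof}

Call $\xi\in Z$ \emph{regular} if every $f\in\cF$ satisfies the following two conditions.
\begin{enumerate}
\item[(i)] There is a number $f(\xi)$ such that $f(y_i)\to f(\xi)$ whenever $y_io\to\xi$ within bounded distance of a ray.
\item[(ii)] For each $\lambda$, the maximum of $\omega_f(q)$ over the cells $q\in\cQ_k$ with $\xi\in\lambda B_q$ tends to zero as $k\to\infty$.
\end{enumerate}
At a regular point we have $f_k(\xi)\to f(\xi)$, by (d).

\begin{lem}\label{lem:regular}
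$\cH^1$-almost every point of $Z$ is regular.
\end{lem}

\begin{proof}
Choose $\sigma<1$ with $\kappa<\sigma^2a$. Fix $f\in\cF$ and integers $R\geq D+1$ and $\lambda\geq1$. Call $q\in\cQ_k$ bad if $\omega_f(q)>\sigma^k$, or if $|f(x_qs)-f(x_q)|>\sigma^k$ for some $|s|\leq R$. By \eqref{eq:energy} and \eqref{eq:omega}, the number of bad cells of level $k$ is $\lesssim_R(\kappa/\sigma^2)^k$. The radii of the bad cells are therefore summable, and the points lying in $\lambda B_q$ for infinitely many bad $q$ form an $\cH^1$-null set.

Let $\xi$ lie outside these countably many null sets. Then (ii) holds. Choose $q_k\in\cQ_k$ with $\xi\in B_{q_k}$. By (b), the sequence $f(x_{q_k})$ is Cauchy. Any sequence as in (i) stays within some distance $R$ of the points $x_{q_k}o$, so $f$ has the same limit along it.
\end{proof}

\subsection{Leaves}
A \emph{leaf} with \emph{value} $u\in E$ is a continuum $K\subset Z$ such that
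\[
f^v(\xi)=\inner uv\quad\text{for all }v\in\cD\text{ and }\cH^1\text{-almost all }\xi\in K.
\]
The value is unique, since $\cH^1(K)>0$. We have $f^v(\gamma y)=\inner{b(\gamma)}v+f^{\pi(\gamma)^*v}(y)$, and $\Gamma$ preserves $\cH^1$-null sets. So if $K$ is a leaf with value $u$, then $\gamma K$ is a leaf with value $\gamma\cdot u$.

\begin{lem}\label{lem:leaves}
Leaves have the following properties.
\begin{enumerate}
\item If every $f\in\cF$ is constant on the regular points of a continuum $K$, then $K$ is a leaf.
\item Let $K$ be a leaf with value $u$ and diameter at least $a^{-k}$. If $K$ meets $B_q$, where $q\in\cQ_k$, then
\[
|f^v(x_q)-\inner uv|\leq C_1\omega_{f^v}(q)\qquad(v\in\cD).
\]
In particular $\|b(x_q)-u\|\leq C_2$ for a constant $C_2$.
\item Leaves with different values have totally disconnected intersection.
\item Given a leaf $K$ with value $u$ and given $\eps>0$, there is $\delta>0$ such that every leaf whose $\delta$-neighborhood contains $K$ has value within $\eps$ of $u$.
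\end{enumerate}
\end{lem}

\begin{proof}
Let $\mu$ be a measure on $K$ given by Lemma~\ref{lem:average}. By that lemma and Lemma~\ref{lem:regular}, $f_N$ converges to $f$ in $L^1(\mu)$, uniformly over $f\in\cF$. Thus the vectors $\sum_{q\in\cQ_N}\big(\int\psi_q\,d\mu\big)b(x_q)$ converge in $E$ to a vector $u$ with $\inner uv=\int f^v\,d\mu$. This proves (1). Letting $j\to\infty$ in Lemma~\ref{lem:average} and using \eqref{eq:omega} proves (2). In (3), the intersection is $\cH^1$-null.

For (4), take $k$ with $a^{-k}\leq\frac12\diam K$. At least $\frac12a^k\diam K$ of the balls of level $k$ meet $K$. If $\delta$ is small, a leaf $K'$ whose $\delta$-neighborhood contains $K$ meets all these balls and has diameter at least $a^{-k}$. Let $u'$ be its value. By (2), we have $|\inner{u-u'}v|\leq2C_1\omega_{f^v}(q)$ for each of these cells. Square, sum and apply \eqref{eq:omega} to obtain
\[
\|u-u'\|^2\lesssim\frac{(\kappa/a)^k}{\diam K}.
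\]
The right side is as small as we wish for large $k$.
\end{proof}

\section{Construction of walls}\label{sec:walls}

From here to the end of Section~\ref{sec:main} we assume that $b$ is unbounded. A \emph{wall} is a cut $Z=U^-\sqcup K\sqcup U^+$ for which $K$ is a leaf. The group $\Gamma$ permutes the walls.

\subsection{Level sets}
For $f\in\cF$, $t\in\R$ and $k_0\geq0$, define the closed set
\[
F(f,t,k_0)=\bigcap_{k\geq k_0}\ \bigcup\big\{\overline{B_q}: q\in\cQ_k,\ |f(x_q)-t|\leq C_1\omega_f(q)\big\}.
\]
It is our substitute for the level set $\{f=t\}$.

\begin{lem}[Level sets separate]\label{lem:separate}
Let $\xi$ and $\eta$ be regular points with $f(\xi)<t<f(\eta)$. Then $F(f,t,k_0)$ separates $\xi$ from $\eta$ for some $k_0$.
\end{lem}

\begin{proof}
Put $\lambda=(\Lambda+1)a+2$. By regularity we can choose $k_0$ so that every cell $q$ of level at least $k_0$ satisfies
\begin{equation}\label{eq:ends}
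\xi\in\lambda B_q\ \Rightarrow\ f(x_q)+C_1\omega_f(q)<t,
\qquad
\eta\in\lambda B_q\ \Rightarrow\ f(x_q)-C_1\omega_f(q)>t.
\end{equation}
In particular $F=F(f,t,k_0)$ contains neither point. For $N\geq k_0$ we have $f_N(\xi)<t<f_N(\eta)$. By Lemma~\ref{lem:cut}, the set $\{f_N=t\}$ contains a cut $K_N$ with $\xi$ and $\eta$ on opposite sides.

Let $k$ be the least integer with $a^{-k}\leq\diam K_N$. We claim that $k<k_0$. By \eqref{eq:cutsize}, all of $K_N$ is within $(\Lambda+1)a^{1-k}$ of one of the two points, say $\xi$. Hence $\xi\in\lambda B_q$ for every cell $q$ of level at most $k$ whose ball meets $K_N$. If $k_0\leq k\leq N$, then Lemma~\ref{lem:average} gives $|t-f(x_q)|\leq C_1\omega_f(q)$ for such a cell of level $k$, contrary to \eqref{eq:ends}. If $k>N$, then \eqref{eq:ends} gives $f_N<t$ on $K_N$, which is also impossible. This proves the claim.

So Lemma~\ref{lem:average} applies to $K_N$ at every level from $k_0$ to $N$. It shows that $K_N\subset F_N$, where $F_N$ is defined like $F$ but using only those levels. The compact sets $F_N$ decrease to $F$. A path from $\xi$ to $\eta$ meets every $F_N$, and therefore meets $F$. Components of open subsets of $Z$ are path connected, so $F$ separates $\xi$ from $\eta$.
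\end{proof}

\begin{lem}[Level sets do not cross]\label{lem:cross}
Let $f,g\in\cF$. For almost every $(t,s)\in\R^2$, the set $F(f,t,k_0)\cap F(g,s,k_1)$ is totally disconnected for all $k_0$ and $k_1$.
\end{lem}

\begin{proof}
Let $n_k(t,s)$ be the number of pairs $q,q'\in\cQ_k$ with $\overline{B_q}\cap\overline{B_{q'}}\neq\emptyset$ such that
\[
|f(x_q)-t|\leq C_1\omega_f(q)\qquad\text{and}\qquad|g(x_{q'})-s|\leq C_1\omega_g(q').
\]
By (a), Cauchy--Schwarz and \eqref{eq:omega},
\[
\iint n_k\,dt\,ds=4C_1^2\sum_{\overline{B_q}\cap\overline{B_{q'}}\neq\emptyset}\omega_f(q)\,\omega_g(q')\lesssim\kappa^k.
\]
Since $\kappa<a$, the series $\sum_ka^{-k}n_k(t,s)$ converges for almost every $(t,s)$. For all large $k$, the intersection in the statement is covered by $n_k(t,s)$ sets of diameter at most $2a^{-k}$. It is therefore $\cH^1$-null whenever the series converges.
\end{proof}

\begin{prop}\label{prop:walls}
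There are $v\in\cD$, points $\xi^-,\xi^+\in Z$, a set $J_0\subset\R$ of positive measure, and walls
\[
Z=U_t^-\sqcup K_t\sqcup U_t^+\qquad(t\in J_0)
\]
with $\xi^\pm\in U_t^\pm$, whose values $u_t$ satisfy $\inner{u_t}v=t$.
\end{prop}

\begin{proof}
If $Z$ were a leaf, Lemma~\ref{lem:leaves}(2) and (c) would show that $b$ is bounded. So by Lemma~\ref{lem:leaves}(1) there are $f=f^v\in\cF$ and regular points $\xi^\pm$ with $f(\xi^-)<f(\xi^+)$. Let $J_0$ consist of those $t$ strictly between these numbers such that, for every $g\in\cF$, the conclusion of Lemma~\ref{lem:cross} holds for almost every $s$. By Fubini's theorem, $J_0$ has full measure in the interval. For $t\in J_0$, Lemmas~\ref{lem:separate} and~\ref{lem:cut} give a cut $K_t\subset F(f,t,k_0)$, for some $k_0$, with $\xi^\pm\in U^\pm_t$.

Suppose that some $g\in\cF$ takes different values at regular points $\zeta,\zeta'\in K_t$. Choose $s$ between these values so that the conclusion of Lemma~\ref{lem:cross} holds. By Lemma~\ref{lem:separate}, some set $F'=F(g,s,k_1)$ separates $\zeta$ from $\zeta'$. But $K_t\cap F'$ is totally disconnected. So $K_t\setminus F'$ is a connected set that contains both points, which is a contradiction. Thus $K_t$ is a leaf by Lemma~\ref{lem:leaves}(1).

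Finally, $f=t$ at every regular point of $F(f,t,k_0)$, by the definitions. Hence $\inner{u_t}v=t$.
\end{proof}

\subsection{Nesting and porosity}

\begin{lem}[Nesting]\label{lem:nest}
If two walls have different values, then some side of the first is disjoint from some side of the second.
\end{lem}

\begin{proof}
Call the walls $K$ and $K'$. The set $T=K\cap K'$ is totally disconnected by Lemma~\ref{lem:leaves}(3). So $K\setminus T$ is connected, and lies in one side of $K'$. Let $O'$ be the other side of $K'$. In the same way, let $O$ be the side of $K$ that is disjoint from $K'$. Then
\[
\partial(O\cap O')\subset(K\cap\overline{O'})\cup(K'\cap\overline O)\subset T.
\]
Thus $O\cap O'$ is open and closed in the connected space $Z\setminus T$. It misses the nonempty set $K\setminus T$, so it is empty.
\end{proof}

\begin{lem}[Porosity]\label{lem:porous}
There is $0<c<1$ with the following property. For all $u\in E$, $\xi\in Z$ and $0<r\leq1$, there is $p\in B(\xi,r)$ such that $B(p,cr)$ lies in one side of every wall that has diameter at least $r$ and value within distance $1$ of $u$.
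\end{lem}

\begin{proof}
First we show that $b(x_q)$ is unbounded as $B_q$ ranges over the balls contained in any nonempty open set $O$. Choose $y_i\in\Gamma$ with $\|b(y_i)\|\to\infty$ and with $y_io$ converging to a point of $Z$. By minimality, after translating the sequence by one element of $\Gamma$ we may assume that the limit lies in $O$. By (c), $y_io$ is within $D$ of some $x_{q_i}o$. Then $B_{q_i}\subset O$ for large $i$, and $\|b(x_{q_i})\|\to\infty$.

Cover $Z$ by finitely many nonempty open sets of diameter less than $1/A$. Inside each, choose two balls $B_q$ and $B_{q'}$ of radius at most $1/(2A)$ with $\|b(x_q)-b(x_{q'})\|>2C_2+2$. Let $r_*$ be the least radius of the chosen balls.

Now let $\gamma$ magnify $B(\xi,r)$, and take a member of the cover that contains $\gamma\xi$. By \eqref{eq:zoom} it lies in $\gamma B(\xi,r)$. One of its two chosen cells, say $q$, satisfies $\|b(x_q)-\gamma\cdot u\|>C_2+1$. Let $K$ be a wall as in the statement. If $\gamma K$ met $B_q$, then $K$ would meet $B(\xi,r)$, and \eqref{eq:zoom} would give $\diam\gamma K\geq1/(2A)$. This would contradict Lemma~\ref{lem:leaves}(2). So $K$ misses $\gamma^{-1}B_q$, which contains $B(p,r_*r/A)$ for $p=\gamma^{-1}p_q$. By Lemma~\ref{lem:llc}(1) we may take $c=r_*/(A\Lambda)$.
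\end{proof}

\section{Proof of Theorem~\ref{thm:cocycle}}\label{sec:main}

Keep the notation of Proposition~\ref{prop:walls}, and put $f=f^v$. We write $|J|$ for the outer Lebesgue measure of $J\subset\R$, so that we need not know how $K_t$ depends on $t$.

\subsection{Choice of constants}
Put $L=4\Lambda+4$ and $c_1=c/(20\Lambda L)$. Since $\kappa<a$, we can choose a positive integer $R$ such that
\begin{equation}\label{eq:R}
\tau:=a^{-R}\leq c/2\qquad\text{and}\qquad c_1a^R>4\kappa^R.
\end{equation}
Next choose a finite set $Y\subset Z$ that meets every ball of radius $c\tau/(AL)$. To each quadruple $(y_1,y_2,y_3,y_4)\in Y^4$ associate the set
\begin{equation}\label{eq:types}
\{\text{values of walls with }y_1,y_2\in U^-\text{ and }y_3,y_4\in U^+\}\subset E.
\end{equation}
There are finitely many such sets. Finally, choose $0<\eps\leq1$ so that each of them either has at most one element or has diameter greater than $2\eps$.

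\subsection{A narrow packet of walls}
For $t,t'\in J_0$, say that a wall $Z=U^-\sqcup K\sqcup U^+$ lies \emph{between} $K_t$ and $K_{t'}$ if
\[
U_t^-\cap U^+=\emptyset\qquad\text{and}\qquad U^-\cap U_{t'}^+=\emptyset.
\]
Note that $K_t$ lies between $K_t$ and $K_t$.

\begin{lem}\label{lem:narrow}
There are $J_1\subset J_0$ with $|J_1|>0$, a vector $u_*\in E$ and a number $\delta_1>0$ such that:
\begin{enumerate}
\item $\diam K_t\geq\delta_1$ and $B(\xi^\pm,\delta_1)\subset U_t^\pm$ for all $t\in J_1$;
\item for all $t,t'\in J_1$, every wall between $K_t$ and $K_{t'}$ has value within $\eps$ of $u_*$.
\end{enumerate}
\end{lem}

\begin{proof}
By countable subadditivity, (1) holds for some $\delta_1$ on a subset of $J_0$ of positive outer measure. Map this subset to pairs of compact sets by $t\mapsto(\overline{U_t^-},\overline{U_t^+})$. The space of such pairs is separable in the Hausdorff metric. So there is $t_*$ in the subset such that every neighborhood of its image has preimage of positive outer measure. Put $u_*=u_{t_*}$, and let $J_1$ be the preimage of the $\delta$-neighborhood, for a small $\delta>0$.

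Let $K$ lie between $K_t$ and $K_{t'}$, with $t,t'\in J_1$. Then $\overline{U_t^-}\subset\overline{U^-}$ and $\overline{U_{t'}^+}\subset\overline{U^+}$. Each point of $K_{t_*}$ lies in the closures of both sides of $K_{t_*}$. It is therefore within $\delta$ of both $\overline{U^-}$ and $\overline{U^+}$. A connected set meeting these two closed sets must meet $K$. So by Lemma~\ref{lem:llc}(1), the $(2\Lambda+1)\delta$-neighborhood of $K$ contains $K_{t_*}$. Lemma~\ref{lem:leaves}(4) now gives (2) if $\delta$ is small enough.
\end{proof}

Fix $r_0=a^{-k_0}\leq\min\{\delta_1,1/L\}$, with $k_0$ an integer, and let $0<r\leq r_0$. Call $p\in Z$ \emph{$r$-free} if, for each $t\in J_1$, the ball $B(p,cr)$ lies in one side of $K_t$. The side may depend on $t$. By Lemmas~\ref{lem:narrow} and~\ref{lem:porous}, every ball of radius $r$ contains an $r$-free point.

For $\zeta\in Z$ and $J\subset J_1$ with $|J|>0$, say that the pair $(\zeta,J)$ is \emph{$r$-split} if there are points $\zeta^-,\zeta^+\in B(\zeta,2r)$ with
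\[
B(\zeta^-,cr)\subset U_t^-\quad\text{and}\quad B(\zeta^+,cr)\subset U_t^+\qquad\text{for all }t\in J.
\]

There is an $r_0$-split pair. To see this, cover $Z$ by finitely many balls of radius $r_0$ with $r_0$-free centers. Choose $J\subset J_1$ with $|J|>0$ such that each center lies on the same side of $K_t$ for all $t\in J$. By Lemma~\ref{lem:narrow}(1), centers occur on both sides. Since $Z$ is connected, some point $\zeta$ lies in two balls whose centers are on opposite sides. Then $(\zeta,J)$ is $r_0$-split.

\subsection{Branching}

\begin{lem}[Branching lemma]\label{lem:branch}
Let $(\zeta,J)$ be $r$-split, where $r\leq r_0$. Then there are $J'\subset J$ with $|J'|\geq|J|/2$, and at least $c_1a^R$ points $\zeta'\in B(\zeta,Lr)$ at mutual distances at least $5L\tau r$, such that each pair $(\zeta',J')$ is $\tau r$-split.
\end{lem}

\begin{proof}
\textit{Step 1.} Half of the walls divide a fine net in the same way.

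Let $\gamma$ magnify $B(\zeta,Lr)$. By \eqref{eq:zoom} and the choice of $Y$, the set $\gamma^{-1}Y$ meets $B(p,c\tau r)$ for every $p\in B(\zeta,Lr)$. Let $Y'$ consist of the points of $\gamma^{-1}Y$ that lie on no $K_t$ with $t\in J$. Put
\[
P_t=Y'\cap U_t^-\qquad(t\in J).
\]
Since $(\zeta,J)$ is $r$-split, there are $y^-,y^+\in Y'$ with $y^\pm\in U_t^\pm$ for all $t\in J$.

For distinct $t,t'\in J$ the values $u_t$ and $u_{t'}$ differ, while $U_t^-\cap U_{t'}^-$ and $U_t^+\cap U_{t'}^+$ are nonempty. By Lemma~\ref{lem:nest}, one of $P_t$ and $P_{t'}$ contains the other. So the sets $P_t$ form a finite chain. Let $P_{t_-}$ be its least member and $P_{t_+}$ its greatest.

We claim that any other member $P$ equals $P_t$ for only one $t$. Pick $y\in P\setminus P_{t_-}$ and $y'\in P_{t_+}\setminus P$. Let $\mathcal W$ be the set of all walls with
\[
y^-,y\in U^-\qquad\text{and}\qquad y',y^+\in U^+.
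\]
Consider a wall in $\mathcal W$ whose value is neither $u_{t_-}$ nor $u_{t_+}$. We have
\[
y^-\in U^-_{t_-}\cap U^-,\qquad y\in U^+_{t_-}\cap U^-,\qquad y^+\in U^+_{t_-}\cap U^+,
\]
so Lemma~\ref{lem:nest} forces $U^-_{t_-}\cap U^+=\emptyset$. In the same way, the points $y^-$, $y'$ and $y^+$ force $U^-\cap U^+_{t_+}=\emptyset$. The wall thus lies between $K_{t_-}$ and $K_{t_+}$. By Lemma~\ref{lem:narrow}(2), which also applies to $u_{t_-}$ and $u_{t_+}$, the values of all walls in $\mathcal W$ form a set of diameter at most $2\eps$.

The isometry $u\mapsto\gamma\cdot u$ carries this set of values onto one of the sets \eqref{eq:types}. By the choice of $\eps$, it has at most one element. But it contains $u_t$ whenever $P_t=P$, and the claim follows.

After deleting finitely many points, $J$ is therefore the union of at most two sets on which $P_t$ is constant. Let $J'$ be one of them with $|J'|\geq|J|/2$.

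\smallskip
\textit{Step 2.} The two sides of these walls come close to each other in many places.

Fix $t\in J'$. Let $N^\pm$ be the closed set of points at distance at most $\tau r$ from the set of $\tau r$-free points in $U_t^\pm$. Then $N^-\cup N^+=Z$. Let $\zeta^\pm$ be as in the definition of an $r$-split pair. Since $B(\zeta^-,cr)\subset U_t^-$ and $\tau\leq c/2$, we have $\dist(\zeta^-,N^+)\geq cr/2$. Likewise $\dist(\zeta^+,N^-)\geq cr/2$.

It follows that $N^-\cap N^+$ separates $\zeta^-$ from $\zeta^+$. By Lemma~\ref{lem:cut}, it contains a continuum of diameter at least $cr/(2\Lambda)$ through a point $\zeta_0\in B(\zeta,(4\Lambda+2)r)$. On this continuum the distance from $\zeta_0$ takes every value in $[0,cr/(4\Lambda)]$. Choose one point $\zeta'$ for each multiple of $5L\tau r$ in that interval. This gives at least $c_1a^R$ points of $B(\zeta,(L-1)r)$, at mutual distances at least $5L\tau r$.

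Each $\zeta'$ lies in $N^-\cap N^+$. So $B(\zeta',2\tau r)$ contains $\tau r$-free points $p^-\in U_t^-$ and $p^+\in U_t^+$. They lie in $B(\zeta,Lr)$, so each ball $B(p^\pm,c\tau r)$ contains a point of $Y'$. Since $P_{t'}=P_t$ for all $t'\in J'$, we conclude that $B(p^\pm,c\tau r)\subset U_{t'}^\pm$ for all $t'\in J'$. Thus $(\zeta',J')$ is $\tau r$-split.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cocycle}]
Suppose that $b$ is unbounded. Start from an $r_0$-split pair and apply Lemma~\ref{lem:branch} repeatedly. After $m$ generations, put $k=k_0+Rm$ and $r=a^{-k}$. We have at least $(c_1a^R)^m$ pairs $(\zeta,J)$ that are $r$-split, each with $|J|\gtrsim2^{-m}$. Here and below the constants do not depend on $m$.

The points $\zeta$ of this generation are at mutual distances at least $Lr$. Indeed, points created from the same parent at a scale $r'$ are at least $5Lr'$ apart, and the descendants of each stay within $Lr'(1+\tau+\tau^2+\cdots)\leq2Lr'$ of it.

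Fix one of these pairs $(\zeta,J)$ and let $t\in J$. The wall $K_t$ has diameter at least $r$, and by \eqref{eq:cutsize} it meets $B(\zeta,Lr)$. Since $\inner{u_t}v=t$, Lemma~\ref{lem:leaves}(2) gives
\[
|t-f(x_q)|\leq C_1\omega_f(q)
\]
for some $q\in\cQ_k$ whose ball meets $B(\zeta,Lr)$. By (a) there are boundedly many such cells. So $J$ is covered by boundedly many intervals of lengths $2C_1\omega_f(q)$, and one of these cells has $\omega_f(q)\gtrsim2^{-m}$.

By (a) and the separation of the points $\zeta$, each cell arises from boundedly many pairs. Hence \eqref{eq:omega} gives
\[
(c_1a^R)^m\,4^{-m}\lesssim\sum_{q\in\cQ_k}\omega_f(q)^2\lesssim\kappa^{Rm}.
\]
For large $m$ this contradicts \eqref{eq:R}.
\end{proof}

\section{Proof of Theorem~\ref{thm:gap}}\label{sec:gap}

Let $\Gamma=\pi_1(M)$ and $X=\widetilde M$, and give $Z=\partial X$ any visual metric.

\subsection{Topological part}
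We check that $Z$ has the Alexander property. If $M$ is negatively curved, then $Z$ is the sphere $S^{n-1}$. In general $Z$ is connected and locally connected, because $\Gamma$ is one-ended \cite{BM,Swa}. Since $\Gamma$ is a hyperbolic Poincar\'e duality group of dimension $n$, its boundary is a homology $(n-1)$-manifold over $\mathbb Z/2$ with the \v Cech cohomology of $S^{n-1}$; see \cite{BM} and \cite[Theorem 2.8]{Bes}. Alexander duality holds in such a space \cite[Section V.9]{Bre}. For a nonempty proper closed subset $T$ it gives, in reduced \v Cech cohomology and homology,
\[
\widetilde H^i(Z\setminus T;\mathbb Z/2)\cong\widetilde H_{n-2-i}(T;\mathbb Z/2).
\]
If $T$ is totally disconnected, the right side vanishes for $i\leq n-3$. Since $n\geq4$, this includes $i=0$ and $i=1$. For empty $T$ we use $\check H^1(Z;\mathbb Z/2)=0$.

\subsection{Analytic part}
Lift a smooth triangulation of $M$ to $\widetilde M$. By the comparison theorem of Gromov--Shubin \cite{GS} (see also \cite[Chapters 2 and 12]{Luck}), zero is in the spectrum of $\Delta_1$ if and only if it is in the spectrum of the combinatorial Laplacian $\delta\delta^*+\delta^*\delta$ on $\ell^2$ 1-cochains. Suppose that it is. Then there are real $\ell^2$ 1-cochains $z_i$ of norm one with $\delta z_i\to0$ and $\delta^*z_i\to0$.

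The complex of $\ell^2$-cochains is $\operatorname{Hom}_\Gamma(C_*(\widetilde M),\ell^2\Gamma)$. Each of its terms is a finite direct sum of copies of $\ell^2\Gamma$, and $\delta$ and $\delta^*$ are given by matrices over the group ring. Let $(\pi,E)$ be the Hilbert space ultrapower of the real regular representation $\lambda_\Gamma$ along a nonprincipal ultrafilter. The sequence $(z_i)$ defines a unit vector
\[
z\in\operatorname{Hom}_\Gamma(C_1(\widetilde M),E)\qquad\text{with}\qquad\delta z=0,\quad\delta^*z=0.
\]
It is not a coboundary, since $z=\delta w$ would give $\|z\|^2=\inner w{\delta^*z}=0$. As $\widetilde M$ is contractible, we obtain $H^1(\Gamma;\pi)\neq0$. An isometric action on a Hilbert space with a bounded orbit has a fixed point, so bounded cocycles are coboundaries. Hence $\pi$ has an unbounded cocycle.

On the other hand, hyperbolic groups have the rapid decay property \cite{Jol,dlH}. That is, there are $C$ and $s$ such that
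\begin{equation}\label{eq:RD}
\|\lambda_\Gamma(\varphi)\|\leq C(1+k)^s\|\varphi\|_{\ell^2}
\end{equation}
for every function $\varphi$ supported in $\{|x|\leq k\}$. The same bound holds for $\pi(\varphi)$. Taking $\varphi(x)=\inner{\pi(x)u}v$ on this ball gives
\[
\sum_{|x|\leq k}\inner{\pi(x)u}v^2\leq C^2(1+k)^{2s}\|u\|^2\|v\|^2.
\]
So \eqref{eq:decay} holds for every $\kappa>1$. This contradicts Theorem~\ref{thm:cocycle}, and proves Theorem~\ref{thm:gap}.\qed

\subsection{Proof of Corollary~\ref{cor:low}}
By the Hodge decomposition, the nonzero spectrum of $\Delta_p$ lies in the union of the spectra of $\Delta_{p-1}$ and $\Delta_{p+1}$. Since $\widetilde M$ has infinite volume, $\Delta_0$ has no kernel. So the gap for $\Delta_1$ gives a gap for $\Delta_0$, and the Hodge star gives gaps for $\Delta_{n-1}$ and $\Delta_n$.

Hyperbolic groups have finite asymptotic dimension \cite{Roe}. Yu \cite{Yu} proved that zero is in the spectrum of some $\Delta_p$ on a uniformly contractible manifold of finite asymptotic dimension, and this applies to $\widetilde M$. If $n=4$, the degree must be $2$. The nonzero spectrum of $\Delta_2$ is bounded away from zero by the previous paragraph, so zero is an isolated eigenvalue. If $n=5$, the degree must be $2$ or $3$, and the Hodge star shows that both occur.\qed

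\section{Questions and remarks}\label{sec:questions}

The threshold in Theorem~\ref{thm:cocycle} is optimal for a cocompact lattice $\Gamma$ acting on $\HH^4$, where $a=e$. Pansu \cite{Pan} showed that $H^1(\Gamma;\ell^p\Gamma)\neq0$ for $3<p<\infty$. Since $\ell^p\Gamma$ is uniformly convex, it then has an unbounded cocycle. If $\varphi$ is supported in $\{|x|\leq k\}$, convolution by $\varphi$ has norm at most $\|\varphi\|_{\ell^1}\lesssim e^{3k/2}\|\varphi\|_{\ell^2}$ on $\ell^\infty\Gamma$. Interpolating with \eqref{eq:RD} shows that $\ell^p\Gamma$ satisfies \eqref{eq:decay} for every $\kappa>e^{3(1-2/p)}$. This bound tends to $e$ as $p$ decreases to $3$. For $\HH^n$ the same computation stops at $e^{n-3}$.

\begin{ques}
If $Z$ is a sphere of dimension $n-1$, does Theorem~\ref{thm:cocycle} hold for all $\kappa<a^{n-3}$?
\end{ques}

Our averages are taken over continua, which are only guaranteed to have dimension one. A positive answer would seem to require averaging over sets of higher dimension.

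\begin{ques}
How does the constant $\lambda_0$ in Theorem~\ref{thm:gap} depend on $M$? If the sectional curvature lies in $[-b^2,-1]$, can it be bounded below in terms of $n$ and $b$ alone?
\end{ques}

The proof argues by contradiction and gives no explicit bound.

\begin{ques}
Let $M$ be a closed $n$-manifold of negative sectional curvature. Does $\Delta_p$ have a spectral gap on $\widetilde M$ for $2\leq p<(n-1)/2$?
\end{ques}

We make no claim in these degrees. Our argument depends on the fact that level sets of functions have two sides.

\end{document}
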